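\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\lara}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Systems with analytic time-dependent coefficients]{A characterisation of well-posed and of strongly hyperbolic systems with analytic time-dependent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
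\subjclass[2020]{Primary 35L45; 35G40; Secondary 35L30; 32B20}
\keywords{Hyperbolic systems, Petrowsky condition, strong hyperbolicity, Gevrey spaces, subanalytic functions.}

\begin{document}

\begin{abstract}
We give an algebraic necessary and sufficient condition for the $H^\infty$ well-posedness of linear evolution systems with analytic time-dependent coefficients. The size, the order, the space dimension and the multiplicities are arbitrary. The condition is a weak $L^1$ bound on those roots of an explicit polynomial which lie in a sector. When it fails, the same roots give the exact Gevrey threshold, which is always rational. We also characterise the first order systems of this class which stay $C^\infty$ well-posed under all lower order terms $B(t,x)$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{CP}
\left\{
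\begin{array}{ll}
\partial_tu=A(t,D_x)u,&\quad (t,x)\in[t_0,T]\times\R^n,\\
u(t_0,x)=u_0(x),&
\end{array}
\right.
\end{equation}
where $0\le t_0<T$, $D_x=-i\partial_x$, and $A(t,\xi)$ is a complex $N\times N$ matrix, polynomial in $\xi$ of degree at most $m$, $m\ge1$, with coefficients real analytic in a neighbourhood of $[0,T]$. Nothing is assumed about the eigenvalues or the Jordan structure of $A$. Scalar equations of any order in $t$ are included through their companion matrix.

Petrowsky \cite{Pe} showed in 1938 that \eqref{CP} is well-posed exactly when the fundamental matrix of $\partial_tV=A(t,\xi)V$ grows at most polynomially in $\xi$. For constant coefficients this can be read off from $A$: by \cite{Pe} and G\aa rding \cite{Ga}, the real parts of the eigenvalues must be bounded above. In the same setting, Kasahara and Yamaguti \cite{KY} characterised the strongly hyperbolic first order systems, that is, those which are well-posed for every lower order term. When $A$ depends on $t$, its eigenvalues no longer decide the question. Moreover, Colombini and Spagnolo \cite{CS} found an equation $\partial_t^2u=a(t)\partial_x^2u$, with $a\ge0$ smooth, which is ill-posed in $C^\infty$. This cannot happen for analytic $a$ \cite{CJS}, so the analytic class is the natural one in which to seek an algebraic criterion.

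For weakly hyperbolic scalar equations of arbitrary order with time-dependent coefficients, conditions ensuring $C^\infty$ well-posedness were found by Colombini and Orr\`u \cite{CO} and by Jannelli and Taglialatela \cite{JT}. Garetto and Ruzhansky \cite{GR13} added lower order terms to the result of \cite{JT}, under Levi conditions which can be computed from the coefficients. Their paper is our starting point. Wakabayashi \cite{W10,W15} treated operators of second and third order and operators with double characteristics, and has obtained necessity results when $n\le2$ or the principal part is semialgebraic. See also \cite{CGOT} for the third order. For systems of any size, sufficient conditions in $C^\infty$ or in Gevrey classes are given in \cite{DS,DA,GR15,GJ,CNR}. Necessary and sufficient conditions are known for systems with characteristics of constant multiplicity (see \cite{Ka,TV} and the references there). Nishitani \cite{N84,N98} obtained them for second order equations and for $2\times2$ systems with analytic coefficients in two independent variables. His book \cite{N14} gives an account of strong hyperbolicity. To our knowledge, for systems of arbitrary size with variable multiplicities no characterisation of well-posedness, of the Gevrey threshold or of strong hyperbolicity was available, even for $n=1$ and coefficients polynomial in $t$.

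Our purpose is to answer these three questions for \eqref{CP}. We do so by changing the unknown. The energy $f=|V|^2$ of every solution satisfies one real scalar equation $Lf=0$ of order at most $N^2$, whose coefficients are polynomials in the entries of $A$, $A^*$ and their derivatives. Let $\rho(t,\xi)$ be the largest modulus of a characteristic root of $L$ in the sector $|\Im\tau|\le\Re\tau$. We prove that
\begin{center}
\emph{\eqref{CP} is well-posed if and only if $\rho(\cdot,\xi)$ is bounded in weak $L^1$.}
\end{center}
In general the growth in $\xi$ of this weak norm determines the Gevrey threshold, and strong hyperbolicity is equivalent to the same bound for a pseudospectral version of $\rho$. The advantage of $f$ over $V$ is its sign. Testing $Lf=0$ against a function $\varphi$ with $L^*\varphi>0$ produces an explicit positive symmetriser, whatever the multiplicities are.

Several ingredients are borrowed. The splitting of $[0,T]$ into boundedly many intervals on which logarithmic derivatives are controlled comes from \cite{CJS,JT,GR13}. Wakabayashi \cite{W10} measures degeneracy by the distance to a finite set depending on $\xi$, and proves necessity along curves, as we do. For constant coefficients our symmetriser reduces to the Lyapunov integral used by Colombini, Nishitani and Rauch \cite{CNR}. Our lower bound uses an indefinite energy in the manner of Chetaev's instability theorem.

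Section \ref{S:prel} defines $L$ and states the results we quote. The theorems are formulated in Section \ref{S:res} and proved in Section \ref{S:proofs}. Section \ref{S:ex} works out the conditions in examples.

\section{Preliminaries}\label{S:prel}

Let $E(t,s,\xi)$ be the fundamental matrix, with $E(s,s,\xi)=I$, of
\begin{equation}\label{eqV}
\partial_tV=A(t,\xi)V.
\end{equation}
For a compact interval $J\subset[0,T]$ and $R\ge2$ put
\[
\K(J,\xi)=\max_{s,t\in J,\ s\le t}\|E(t,s,\xi)\|\ge1,\qquad G(R)=\max_{|\xi|\le R}\K([0,T],\xi).
\]
We call \eqref{CP} \emph{well-posed in $H^\infty$} if for each $l$ there is $l'$ such that the operators $E(t,s,D_x)$, $0\le s\le t\le T$, are uniformly bounded from $H^{l'}$ to $H^l$. For $p>1$ let $H_{p,\eps}=e^{-\eps\lara{D_x}^{1/p}}L^2$, where $\lara\xi=(1+|\xi|^2)^{1/2}$. The problem is \emph{well-posed in the Gevrey--Roumieu class of order $p$} if for each $\eps>0$ there is $\eps'>0$ such that these operators are uniformly bounded from $H_{p,\eps}$ to $H_{p,\eps'}$. For the \emph{Gevrey--Beurling class}, $\eps'$ is given and $\eps$ is to be found. By Plancherel's theorem the three properties are equivalent, respectively, to
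\begin{equation}\label{Petr}
\log G(R)=O(\log R),\qquad \log G(R)=o(R^{1/p}),\qquad \log G(R)=O(R^{1/p}).
\end{equation}

\begin{remark}\label{rem:first}
Let $m=1$. Then $H^\infty$ well-posedness is the same as \emph{$C^\infty$ well-posedness}, meaning unique solvability in $C^1([0,T];C^\infty(\R^n))$ for all smooth data at $t_0=0$. Indeed, in the latter case the closed graph theorem, applied to the data $e^{ix\cdot\xi}v$, bounds $E(t,0,\xi)$ polynomially. The function $\log|\det E(t,0,\xi)|=\int_0^t\Re\tr A\,ds$ is affine in $\xi$ and at most $C\log(2+|\xi|)$, so it does not depend on $\xi$. Hence \emph{$\Re\tr A$ is bounded}, and by Cramer's rule \emph{$E(t,s,\xi)$ is polynomially bounded for all $s,t\in[0,T]$}.

Conversely, $E(t,s,\cdot)$ is entire of exponential type $O(|t-s|)$. If it is polynomially bounded on $\R^n$, the Paley--Wiener--Schwartz theorem shows that the kernel of $E(t,s,D_x)$ is supported in a ball $|x|\le C|t-s|$. This gives existence in $C^\infty$ and, by duality, uniqueness. The same argument applies to scalar Kovalevskian equations, as considered in \cite{JT,GR13}.
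\end{remark}

We now introduce the equation for the energy. Define Hermitian matrices by
\begin{equation}\label{Qk}
Q_0=I,\qquad Q_{k+1}=\partial_tQ_k+A^*Q_k+Q_kA.
\end{equation}
Every solution of \eqref{eqV} satisfies $\partial_t^k|V|^2=\lara{Q_kV,V}$. Let $\mathcal O$ be the ring of real functions which are polynomial in $\xi$ with coefficients analytic on $[0,T]$. Let $r$ be the least integer such that $Q_0,\dots,Q_r$ are linearly dependent over $\mathcal O$. Then $1\le r\le N^2$, and the Gram determinant $\Delta=\det(\tr Q_jQ_k)_{0\le j,k<r}$ is not identically zero. Fix a relation
\begin{equation}\label{rel}
\sum_{k=0}^ra_kQ_k=0,\qquad a_k\in\mathcal O,\quad a_r\not\equiv0.
\end{equation}
For instance, one can take for the $a_k$ the signed maximal minors of the matrix $(\tr Q_jQ_k)_{j<r,\,k\le r}$. We set
\[
L=\sum_{k=0}^ra_k(t,\xi)\partial_t^k,\qquad q(t,\xi,\tau)=\sum_{k=0}^ra_k(t,\xi)\tau^k,
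\]
so that $L|V|^2=0$, and we call $q$ the \emph{energy polynomial}. The relation \eqref{rel} is unique up to a scalar factor, so the roots of $q$ are determined by $A$. Let $X$ be the set of $\xi$ for which $(a_r\Delta)(\cdot,\xi)\not\equiv0$. It is the complement of a proper algebraic set, and hence is dense in $\R^n$.

We shall use two groups of known results. The first concerns globally subanalytic sets and functions, which we call \emph{definable}. This class contains $\mathcal O$ and all semialgebraic sets. It is closed under Boolean operations and projections, and hence under forming suprema, derivatives and roots of polynomials. For (i)--(iii) below see \cite{vdD,DM}. Part (iv) is the preparation theorem of Parusi\'nski and Lion--Rolin; see \cite{LR,DSp}.

\begin{thm}\label{thm:omin}
\leavevmode
\begin{itemize}
\item[(i)] The members of a definable family of subsets of $\R$ have a bounded number of connected components.
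\item[(ii)] From a definable family of nonempty sets one can choose points depending definably on the parameter.
\item[(iii)] A definable function of $R$ is, for large $R$, a meromorphic function of $R^{-1/l}$ near $0$, for some integer $l\ge1$. In particular it vanishes for large $R$, or is asymptotic to $cR^\kappa$ with $c\neq0$ and $\kappa\in\mathbb Q$.
\item[(iv)] Let $f(t,\xi)$, $t\in[0,T]$, be real and definable, and let $k\ge1$. There is a definable family of finite sets $Z(\xi)$ such that, on each component of $[0,T]\setminus Z(\xi)$, the function $f(\cdot,\xi)$ is monotone, of class $C^k$, and of the form $c|t-\theta|^\alpha U(t,\xi)$. Here $c$ and $\theta$ do not depend on $t$, $\theta$ lies outside the component, $\alpha$ belongs to a fixed finite set, and $U$ is definable with $\frac12\le U\le\frac32$.
\end{itemize}
\end{thm}

The second is the formal reduction of singularly perturbed systems away from turning points. It is needed only in Section \ref{ss:nec}.

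\begin{thm}[\cite{Tu}, {\cite[Chapter II]{Wa}}]\label{thm:Tur}
Let $\mathcal A(y,\eps)$ be a matrix such that $\eps^j\mathcal A$ is holomorphic near $(y_0,0)$ for some $j$, with $y_0$ real. After $\eps$ is replaced by a suitable root of itself, the system $\partial_yU=\mathcal AU$ has a formal solution $\widehat Ye^{\Psi}$ on some real interval $J_0$ close to $y_0$, of the following form. The series $\widehat Y=\sum_{k\ge0}Y_k(y)\eps^k$ has a nonzero formal determinant, $\Psi$ is a diagonal polynomial in $1/\eps$ without constant term, and all coefficients are analytic on $J_0$.
\end{thm}

\section{Results}\label{S:res}

For $\xi\in X$ define
\begin{equation}\label{rho}
\rho(t,\xi)=\sup\{|\tau|:\ q(t,\xi,\tau)=0,\ |\Im\tau|\le\Re\tau\}.
\end{equation}
Throughout, the supremum of the empty set is $0$. We put $\rho=0$ at the finitely many $t$ where $a_r(t,\xi)=0$. The weak $L^1$ norm is
\[
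\|f\|_{1,\infty}=\sup_{\lambda>0}\lambda\,\big|\{t\in[0,T]:|f(t)|>\lambda\}\big|.
\]

\begin{thm}\label{thm:A}
The Cauchy problem \eqref{CP} is well-posed in $H^\infty$ if and only if
\begin{equation}\label{condA}
\sup_{\xi\in X}\|\rho(\cdot,\xi)\|_{1,\infty}<\infty.
\end{equation}
For first order systems and for scalar Kovalevskian equations, \eqref{condA} is also necessary and sufficient for $C^\infty$ well-posedness.
\end{thm}

If \eqref{condA} fails, $\rho$ gives the exact order of growth of the solutions. We write $f\asymp g$ when $cg\le f\le Cg$ with positive constants, and put
\[
\Lambda(R)=\sup_{\xi\in X,\,|\xi|\le R}\|\rho(\cdot,\xi)\|_{1,\infty},\qquad
\mathcal I(R)=\sup_{\xi\in X,\,|\xi|\le R}\int_0^T\min(\rho,R^m)\,dt.
\]

\begin{thm}\label{thm:B}
The function $\Lambda$ is finite. If \eqref{condA} fails, there are a rational number $\kappa\in(0,m]$ and $\nu\in\{0,1\}$ such that, for large $R$,
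\[
\Lambda(R)\asymp R^\kappa,\qquad \log G(R)\asymp\mathcal I(R)\asymp R^\kappa(\log R)^\nu.
\]
\end{thm}

By \eqref{Petr} this decides well-posedness in every Gevrey class, including the critical one.

\begin{cor}\label{cor}
Suppose that \eqref{condA} fails. Then \eqref{CP} is well-posed in the Gevrey--Roumieu class of order $p$ if and only if $p<1/\kappa$. It is well-posed in the Gevrey--Beurling class of order $p$ if and only if $p<1/\kappa$, or $p=1/\kappa$ and $\nu=0$. In particular, a problem \eqref{CP} which is well-posed in all Gevrey classes is well-posed in $H^\infty$.
\end{cor}

The last assertion is false for smooth coefficients, since the example of \cite{CS} is well-posed in all Gevrey classes by \cite{CJS}. The value $\nu=1$ does occur for hyperbolic equations; see Example \ref{ex:log}.

For strong hyperbolicity we need one more object, the matrix polynomial
\begin{equation}\label{P}
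P(t,\xi,\gamma)=\sum_{0\le j<k\le r}\big((\gamma-\partial_t)^{k-1-j}a_k\big)\,Q_j.
\end{equation}
The quotient $P/q$ plays the role of a resolvent. Where $a_r\ne0$ we set
\begin{equation}\label{sigma}
\sigma(t,\xi)=\sup\{\gamma>0:\ \|P(t,\xi,\gamma)\|\ge\gamma\,|q(t,\xi,\gamma)|\},
\end{equation}
which is finite because $P$ has degree less than $r$ in $\gamma$. Elsewhere we set $\sigma=0$.

\begin{thm}\label{thm:C}
Let $A(t,D_x)=\sum_{j=1}^nA_j(t)\partial_{x_j}+A_0(t)$ have analytic coefficients. The following are equivalent.
\begin{itemize}
\item[(i)] For every constant matrix $B$, the Cauchy problem for $A+B$ is $C^\infty$ well-posed.
\item[(ii)] For all $t_0\in[0,T)$, all $u_0\in C^\infty(\R^n)$, and all $B$ and $f$ with entries in $L^\infty([0,T];C^\infty(\R^n))$, the problem
\[
\partial_tu=A(t,D_x)u+B(t,x)u+f,\qquad u(t_0)=u_0,
\]
has a unique solution $u\in W^{1,\infty}([t_0,T];C^\infty(\R^n))$.
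\item[(iii)] One has
\begin{equation}\label{condC}
\sup_{\xi\in X}\|(\rho+\sigma)(\cdot,\xi)\|_{1,\infty}<\infty.
\end{equation}
\end{itemize}
\end{thm}

The theorem holds for every choice of the relation \eqref{rel}, although $\sigma$ itself depends on that choice.

\section{Proofs}\label{S:proofs}

Constants are independent of $t$ and $\xi$ unless the contrary is indicated. We often omit $\xi$ from the notation.

\subsection{The symmetriser $S$}

For a real function $\varphi(t)$ of class $C^r$ put
\[
S[\varphi]=\sum_{0\le j<k\le r}\big((-\partial_t)^{k-1-j}(a_k\varphi)\big)Q_j,\qquad
w[\varphi]=L^*\varphi=\sum_{k=0}^r(-\partial_t)^k(a_k\varphi).
\]
Then $S[e^{-\gamma t}]=e^{-\gamma t}P(t,\gamma)$ for constant $\gamma$. Consequently,
\begin{equation}\label{SP}
S[\varphi]=\sum_jP_j\,(-\partial_t)^j\varphi,\qquad\text{where }P=\sum_jP_j\gamma^j.
\end{equation}

\begin{lem}\label{lem:Lag}
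With $S=S[\varphi]$ and $w=w[\varphi]$ one has
\begin{equation}\label{Lyap}
\partial_tS+A^*S+SA=-wI.
\end{equation}
Hence $\partial_t\lara{SV,V}=-w|V|^2$ for every solution of \eqref{eqV}.
\end{lem}

\begin{proof}
Let $c_{kj}=(-\partial_t)^{k-1-j}(a_k\varphi)$, so that $\partial_tc_{kj}=-c_{k,j-1}$. By \eqref{Qk}, the left side of \eqref{Lyap} is
\[
\sum_k\sum_{j=0}^{k-1}(c_{kj}Q_{j+1}-c_{k,j-1}Q_j)=\sum_k\big(a_k\varphi Q_k-(-\partial_t)^k(a_k\varphi)I\big).
\]
This equals $-wI$ by \eqref{rel}.
\end{proof}

The sign of $w$ will come from an elementary inequality. Put $[q](t,\gamma)=\sum_k|a_k(t)|\gamma^k$. Suppose that $a_r(t)\ne0$ and that all roots $\tau_j$ of $q(t,\cdot)$ satisfy $|\tau-\tau_j|\ge\theta|\tau|$, with $\theta>0$. Then $|\tau|+|\tau_j|\le(1+2/\theta)|\tau-\tau_j|$, and therefore
\begin{equation}\label{ell}
|q(t,\tau)|\le[q](t,|\tau|)\le|a_r|\prod_j(|\tau|+|\tau_j|)\le(1+2/\theta)^r|q(t,\tau)|.
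\end{equation}
We call $\gamma>0$ \emph{nonresonant} at $(t,\xi)$ if $q$ has no root in the disc $|\tau-\gamma|<\gamma/2$. Every $\gamma>2\rho$ is nonresonant. If $\rho>0$, the discs belonging to $\gamma=4^{-j}\rho$, $1\le j\le r+1$, are disjoint, so at least one of these values is nonresonant too. We denote the largest such value by $\mu(t,\xi)\rho(t,\xi)$, and put $\mu=1/4$ where $\rho=0$.

\subsection{A technical lemma about definable functions on an interval}

\begin{lem}\label{lem:tame}
Let finitely many real definable functions $f(t,\xi)$ on $[0,T]\times X$ and an integer $k$ be given. There is a definable family of finite sets $Z(\xi)\subset[0,T]$ of bounded cardinality, containing $0$ and $T$, such that each $f(\cdot,\xi)$ is of class $C^k$ outside $Z(\xi)$ and
\begin{equation}\label{tame}
|\partial_t^jf|\le C|f|\,d^{-j}\quad(j\le k),\qquad\text{where } d(t,\xi)=\dist(t,Z(\xi)).
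\end{equation}
\end{lem}

\begin{proof}
The estimate persists when $Z$ is enlarged, and derivatives of definable functions are definable. So it suffices to treat one function and $j=1$. Write $f=c|t-\theta|^\alpha U$ as in Theorem \ref{thm:omin}(iv), and enlarge $Z$ so that $\partial_tU$ is monotone and of constant sign on each component. Integrating on the side of $t$ where $|\partial_tU|$ is larger gives $|\partial_tU(t)|\,d(t)\le1$. Since $|t-\theta|\ge d(t)$, we get $|\partial_tf|\le(|\alpha|+2)|f|/d$.
\end{proof}

We call the components of $[0,T]\setminus Z(\xi)$ \emph{cells}. If $J$ is a compact interval in a cell and $\delta=\min_Jd$, then
\begin{equation}\label{logint}
\log(1+|J|/\delta)\le\int_J\frac{dt}d\le2\log(1+|J|/\delta).
\end{equation}
The first inequality uses only that $d$ is positive and $1$-Lipschitz. A function satisfying \eqref{tame} changes on $J$ at most by a factor $\exp(C\int_Jd^{-1}dt)$. In particular, on a cell it vanishes either identically or nowhere, and it is comparable to $f(t)$ on $[t,t+d(t)/2]$. Since also $|\{d<\delta\}|\le C\delta$, we have
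\begin{equation}\label{weak}
\|f(\cdot,\xi)\|_{1,\infty}\asymp\sup_t|f(t,\xi)|\,d(t,\xi).
\end{equation}

The functions $a_k(\cdot,\xi)$ lie in a fixed finite-dimensional space of analytic functions on $[0,T]$. By compactness there is $j_0$ such that the expressions $\sum_{j\le j_0}|a^{(j)}(t)|$, $t\in[0,T]$, are uniformly equivalent norms on this space. \emph{We now fix $Z$ by applying Lemma \ref{lem:tame}, with $k=\max(r,j_0)$, to $a_0,\dots,a_r,\Delta,\rho,\sigma,\mu$.} Then $a_r\Delta$ has no zero in any cell, and $\mu$ is constant on each cell. Higher derivatives of $a_k$ are bounded by the above norms, so
\begin{equation}\label{aall}
|\partial_t^ja_k|\le C_j|a_k|\,d^{-j}\qquad\text{for every }j.
\end{equation}

Fix $C_0$ so that on each cell $(a,b)$ the functions $\gamma=\rho$, $(t-a)^{-1}$ and $(b-t)^{-1}$ satisfy
\begin{equation}\label{gam}
|\partial_t^j\gamma|\le C_0\gamma\,d^{-j},\qquad j\le r.
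\end{equation}
Their linear combinations with nonnegative coefficients satisfy \eqref{gam} as well. A function $\gamma(t)$ on a subinterval of a cell is \emph{admissible} if it satisfies \eqref{gam}, is everywhere nonresonant, and has $\gamma d\ge K_0$. The constant $K_0\ge1$ is fixed by the next lemma.

\begin{lem}\label{lem:sym}
If $K_0$ is large enough, the following holds. Let $\gamma$ be admissible, let $\varphi\ne0$ be a real solution of $\varphi'=-\gamma\varphi$, and put $W=[q](t,\gamma(t))|\varphi|$. Then, for a suitable choice of the sign of $\varphi$,
\begin{equation}\label{Sw}
w[\varphi]\asymp W,\qquad|\partial_t\log W|\le C\gamma,\qquad\|S[\varphi]\|\le C\lara\xi^{mr}W.
\end{equation}
If $\gamma$ is admissible on a whole cell $(a,b)$, then $S=S[\varphi]$ is positive definite, and every solution of \eqref{eqV} satisfies
\begin{equation}\label{pos}
\lara{S(s)V(s),V(s)}=\int_s^bw[\varphi]\,|V|^2\,dt,\qquad a<s<b.
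\end{equation}
\end{lem}

\begin{proof}
By \eqref{aall}, \eqref{gam} and the Leibniz rule,
\[
(-\partial_t)^j(a_k\varphi)=a_k\gamma^j\varphi\,\big(1+O((\gamma d)^{-1})\big),\qquad j\le r.
\]
Hence $w[\varphi]=q(t,\gamma)\varphi+O(W/K_0)$. By \eqref{ell}, $q(t,\gamma)\varphi$ has constant sign and modulus comparable to $W$. This proves the first estimate. The second follows from \eqref{aall} and \eqref{gam}. The third follows from the displayed formula, since $\gamma\ge1/T$ and $\|Q_j\|\le C\lara\xi^{mj}$.

For fixed $\xi$ we have $\|S\|\le C_\xi\gamma^r|\varphi|$, and $\partial_t\log(\gamma^r|\varphi|)\le(rC_0-K_0)/d\le-1/d$. Thus $S(t)\to0$ as $t\to b$, and Lemma \ref{lem:Lag} gives \eqref{pos}.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:up}
For $R\ge2$ one has $\log G(R)\le C\log R+C\,\mathcal I(R)$.
\end{proposition}

\begin{proof}
Let $\xi\in X$ and $|\xi|\le R$. On each cell $(a,b)$ the function
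\[
\gamma=2\rho+\frac{K_0}{t-a}+\frac{K_0}{b-t}
\]
is admissible. For $a<s\le t<b$, Lemma \ref{lem:sym} gives
\[
\int_s^t|V|^2\,dt'\le CR^{mr}\exp\Big(C\int_s^t\gamma\,dt'\Big)|V(s)|^2.
\]
Since $\|A\|\le CR^m$, the function $|V|$ changes by a bounded factor on intervals of length $R^{-m}$. Distinguishing the cases $t-s\le R^{-m}$ and $t-s>R^{-m}$, we get
\[
\log\|E(t,s,\xi)\|\le C\log R+C\int_s^t\gamma\,dt'.
\]
By Theorem \ref{thm:omin}(i), the set where $\gamma\le R^m$ consists of boundedly many compact intervals. We use the last estimate on these, and Gronwall's lemma with $\|A\|\le CR^m$ on the rest of $[0,T]$. The result is
\[
\log\K([0,T],\xi)\le C\log R+C\int_0^T\min(\gamma,R^m)\,dt.
\]
Finally, $\gamma\le2\rho+2K_0/d$ and $\int_0^T\min(1/d,R^m)\,dt\le C\log R$. The bound extends to $\xi\notin X$ by continuity.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:low}
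Let $\xi=\xi(R)\in X$, and an interval $J=[\alpha(R),\beta(R)]$ contained in a cell, depend definably on a large parameter $R$. Suppose that $\rho d\ge R^\delta$ on $J$ for some $\delta>0$. Then, for large $R$,
\[
\log\K(J,\xi)\ge c\int_J\rho\,dt-C\log R,
\]
where $c>0$ and $C$ do not depend on $R$.
\end{proposition}

\begin{proof}
The maxima over $J$ of $|a_r|^{-1}$, $\Delta^{-1}$, $|a_k|$, $\|Q_k\|$, $\|A\|$, $|\xi|$ and $\rho$ are finite definable functions of $R$. Hence they are bounded by a power of $R$. Let $\ell$ be a large constant. We write $M$ for various exponents independent of $\ell$, and take $R$ large in terms of $\ell$. Put
\[
h=\frac{\ell\log R}{\rho(\alpha)},\qquad t_1=\alpha+h,\qquad J_1=[\alpha,t_1].
\]
Since $h/d(\alpha)\to0$, the functions $a_k$, $\rho$ and $d$ change on $[\alpha,\alpha+2h]$ by factors $1+o(1)$. If $\beta\le\alpha+2h$, then $\int_J\rho\,dt\le3\ell\log R$ and there is nothing to prove. Assume $\beta>\alpha+2h$, and write $\rho_1=\rho(t_1)$, $d_1=d(t_1)$.

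\smallskip
\emph{Step 1: an approximate solution of $Lf=0$.} There is a root $\tau_1$ of $q(t_1,\cdot)$ with $|\tau_1|=\rho_1$ and $\Re\tau_1\ge\rho_1/\sqrt2$. Choose a circle $\Gamma$ around $\tau_1$, of radius between $\rho_1/10$ and $\rho_1/5$, whose distance from all roots is at least $c\rho_1$. On $\Gamma$ we have $\Re\tau\ge\rho_1/2$. By \eqref{ell}, $|q(t,\tau)|\asymp[q](t_1,\rho_1)$ on $J_1\times\Gamma$. Write
\[
e^{-\tau t}Le^{\tau t}=q(t,\tau)+\mathcal R,\qquad\mathcal R=\sum_{j\ge1}\frac1{j!}(\partial_\tau^jq)\,\partial_t^j,
\]
and define
\[
v_0=\frac{\partial_\tau q(t_1,\tau)}{q(t,\tau)},\qquad v_{k+1}=-q^{-1}\mathcal Rv_k.
\]
Induction with \eqref{aall} gives $|\partial_t^jv_k|\le C_{jk}\rho_1^{-1}(\rho_1d_1)^{-k}d_1^{-j}$ on $J_1\times\Gamma$. Fix an integer $k_0\ge\ell/\delta$ and put
\[
f(t)=\frac1{2\pi i}\oint_\Gamma e^{\tau(t-t_1)}\sum_{k<k_0}v_k(t,\tau)\,d\tau.
\]
By the argument principle, the contribution of $v_0$ to $f(t_1)$ is a positive integer. Also $(q+\mathcal R)\sum_{k<k_0}v_k=\partial_\tau q(t_1,\tau)-qv_{k_0}$, and the polynomial term does not contribute to $Lf$. Therefore
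\begin{equation}\label{quasi}
|f(t_1)|\ge\tfrac12,\qquad\sum_{j<r}|f^{(j)}(\alpha)|+\max_{J_1}|Lf|\le R^{M-\ell/2}.
\end{equation}

\smallskip
\emph{Step 2: growth on a short interval.} Let $s\in J$ and $y\in\C^r$. Since $\Delta(s)\ge R^{-M}$, there is a matrix $H$ with $\tr(Q_j(s)H)=y_j$ for $0\le j<r$ and $\|H\|\le R^M|y|$. The $j$th derivative of $t\mapsto\tr(E(t,s)HE(t,s)^*)$ is $\tr(Q_jEHE^*)$. By \eqref{rel}, this function is the element of the kernel of $L$ with Cauchy data $y$ at $s$. Duhamel's formula for $L$ and \eqref{quasi} now give
\[
\tfrac12\le R^{M-\ell/2}\max_{s\in J_1}\|E(t_1,s)\|^2.
\]
So there are $s_1\in J_1$ and a solution of \eqref{eqV} with $|V(s_1)|=1$ and $|V(t_1)|^2\ge R^{\ell/2-M}$.

\smallskip
\emph{Step 3: the growth continues.} The function $\gamma=\mu\rho$ is admissible on $J$, and $4^{-r-1}\le\mu\le1/4$. Take $\varphi$ as in Lemma \ref{lem:sym}, with $|\varphi(s_1)|=1$. On $J$ we have $w\ge R^{-M}|\varphi|$ and $\|S\|\le R^M|\varphi|$. Moreover $|\varphi(t_1)|\ge R^{-\ell/4-1}$. Since $\|A\|$ and $\gamma$ are bounded by powers of $R$, the product $|\varphi||V|^2$ changes by a bounded factor on an interval $[t_1,t_1+R^{-M}]\subset J$. Hence, by Lemma \ref{lem:Lag},
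\[
\lara{SV,V}(\beta)=\lara{SV,V}(s_1)-\int_{s_1}^\beta w|V|^2\,dt\le R^M-R^{\ell/4-M}\le-1,
\]
once $\ell$ is fixed large enough. It follows that $R^M|\varphi(\beta)||V(\beta)|^2\ge1$, that is,
\[
2\log|V(\beta)|\ge\mu\int_{s_1}^\beta\rho\,dt-M\log R.
\]
As $\int_\alpha^{s_1}\rho\,dt\le2\ell\log R$, the proof is complete.
\end{proof}

\subsection{Well-posedness of the Cauchy problem \eqref{CP}}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The function $\Lambda$ is definable, since the measures in its definition are sums of lengths of boundedly many intervals. By \eqref{weak}, $\Lambda(R)$ is comparable to the supremum of $\rho d$ over $|\xi|\le R$. Hence
\begin{equation}\label{Icrude}
\mathcal I(R)\le C+\sup_{\xi\in X,\,|\xi|\le R}\int_{\{d\ge R^{-m}\}}\rho\,dt\le C(1+\Lambda(R))\log R.
\end{equation}
If \eqref{condA} holds, Proposition \ref{prop:up} gives $\log G(R)=O(\log R)$, so \eqref{CP} is well-posed.

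Next let $(t(R),\xi(R))$ be a definable curve on which $\rho d\ge cR^\delta$, with $\delta>0$. Proposition \ref{prop:low}, applied to $J=[t,t+d/2]$, yields
\begin{equation}\label{curve}
\log\K([0,T],\xi(R))\ge c'R^\delta\qquad\text{for large }R.
\end{equation}
If $\Lambda(R_1)$ were infinite, Theorem \ref{thm:omin}(ii) would give such a curve with $|\xi(R)|\le R_1$, contradicting $G(R_1)<\infty$. So $\Lambda$ is finite. If it is unbounded, Theorem \ref{thm:omin}(iii) gives $\Lambda(R)\asymp R^\kappa$ with $\kappa>0$ rational. There is then a curve as above with $|\xi(R)|\le R$ and $\delta=\kappa$, so
\begin{equation}\label{Glow}
\log G(R)\ge cR^\kappa.
\end{equation}
Together with Remark \ref{rem:first}, this proves Theorem \ref{thm:A}. Gronwall's lemma shows that $\kappa\le m$.

It remains to determine the logarithmic factor. For $R\ge2$ and $y\ge1$, let $F(R,y)$ be the supremum of $\min_J\rho d$ over all $\xi\in X$ with $|\xi|\le R$ and all compact intervals $J$ such that
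\[
\min_Jd\ge R^{-m},\qquad|J|\ge y\min_Jd.
\]
This function is definable, nonincreasing in $y$, bounded by $CR^\kappa$, and zero for $y>TR^m$. Put $F_*(y)=\sup_RR^{-\kappa}F(R,y)$.

Suppose first that $F_*(y)\to0$ as $y\to\infty$. By Theorem \ref{thm:omin}(iii), $F_*(y)\le Cy^{-\delta}$ for some $\delta>0$. The set of $t$ where $d\ge R^{-m}$ and $\rho d>F(R,y)$ has boundedly many components, and every compact interval $J$ in it satisfies $|J|<y\min_Jd$. By \eqref{logint}, its measure with respect to $dt/d$ is at most $C\log(1+y)$. Splitting the integral in \eqref{Icrude} at the levels $\rho d=F(R,2^j)$, we obtain
\[
\mathcal I(R)\le CR^\kappa+C\sum_{j\ge0}(j+1)F(R,2^j)\le CR^\kappa.
\]
With \eqref{Glow} and Proposition \ref{prop:up}, this proves Theorem \ref{thm:B} with $\nu=0$.

Otherwise $F_*>c$ everywhere, for some $c>0$. The definable function $R\mapsto\sup\{y:F(R,y)>cR^\kappa\}$ is then unbounded, and it is at most $TR^m$. So it exceeds $R^\delta$ for some $\delta>0$ and all large $R$. We can therefore choose $\xi(R)$ and $J(R)$ definably with $|\xi(R)|\le R$, $\rho d\ge cR^\kappa$ on $J$, and $|J|\ge R^\delta\min_Jd$. By \eqref{logint}, $\int_J\rho\,dt\ge c\delta R^\kappa\log R$. Proposition \ref{prop:low} gives $\log G(R)\ge c'R^\kappa\log R$. With \eqref{Icrude} and Proposition \ref{prop:up}, this proves Theorem \ref{thm:B} with $\nu=1$.
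\end{proof}

\subsection{Strong hyperbolicity: sufficiency}\label{ss:suf}

In this subsection $m=1$ and \eqref{condC} holds. By \eqref{weak}, $\rho+\sigma\le C/d$. By Theorem \ref{thm:A} the problem \eqref{CP} is well-posed, so Remark \ref{rem:first} applies. We first show that the solutions are amplified locally by at most the first power of the inverse distance to a finite set.

\begin{lem}\label{lem:star}
There are $C$, $M$ and finite sets $Z'(\xi)\subset[0,T]$, $\xi\in\R^n$, nonempty and of bounded cardinality, such that
\begin{equation}\label{star}
\K(J,\xi)\le C\delta^{-1}(1+|J|/\delta)^M\qquad\text{whenever }\dist(J,Z'(\xi))\ge\delta>0.
\end{equation}
\end{lem}

\begin{proof}
Let $\xi\in X$. On each cell $(a,b)$ take
\[
\gamma=\frac K{t-a}+\frac K{b-t},\qquad\varphi=\pm\Big(\frac{b-t}{t-a}\Big)^K,
\]
where $K\ge K_0$ is a fixed integer such that $\gamma>2\rho+\sigma$. By Lemma \ref{lem:sym}, $S=S[\varphi]$ is positive definite and $w\asymp W$. By \eqref{sigma}, $\|P(t,\gamma')\|\le C\gamma\,[q](t,\gamma)$ for $\gamma\le\gamma'\le2\gamma$. All norms on polynomials of degree less than $r$ are equivalent, so $\sum_j\|P_j\|\gamma^j$ obeys a bound of the same form. Then \eqref{SP} gives
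\[
S\le C\,\frac wd\,I.
\]

For a lower bound we use the determinant. The function $\det S$ is definable in $(t,\xi)$. Apply Lemma \ref{lem:tame} to it, obtaining $Z'\supset Z$ with distance function $d'\le d$. Multiplying \eqref{Lyap} by $S^{-1}$ and taking traces, we find
\[
w\tr S^{-1}=-\partial_t\log\det S-2\Re\tr A\le C/d'.
\]
Thus $S\ge c\,wd'I$. Since $\lara{SV,V}$ is nonincreasing, for $s\le t$ in $J$ we get
\[
\|E(t,s,\xi)\|^2\le\frac{C\,w(s)}{d(s)\,d'(t)\,w(t)}\le C\delta^{-2}\exp\Big(C\int_J\frac{dt}d\Big),
\]
and \eqref{logint} gives \eqref{star}. For $\xi\notin X$, take $\xi_j\to\xi$ in $X$ such that the sets $Z'(\xi_j)$ converge in the Hausdorff metric, and let $Z'(\xi)$ be their limit.
\end{proof}

A term $B(t,x)$ couples different frequencies, and $Z'(\xi)$ may vary irregularly with $\xi$. We use the finite speed of propagation to replace it by a weight which varies slowly.

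\begin{lem}\label{lem:weight}
There is $C_1$ with the following property. For every large $\lambda_0$ there is a continuous function $g\ge1$ on $[0,T]\times\R^n$, of polynomial growth in $\xi$, such that $\Phi(t,\xi)=\int_0^tg(s,\xi)\,ds$ satisfies
\begin{gather}
\|E(t,s,\xi)\|\le C_1\min\{g(s,\xi),g(t,\xi)\}\,e^{C_1(\Phi(t,\xi)-\Phi(s,\xi))},\qquad s\le t,\label{Eg}\\
|\Phi(t,\xi+\zeta)-\Phi(t,\xi)|\le\omega_{\lambda_0}(\zeta)\le C_1\log(2+|\zeta|).\label{Phi}
\end{gather}
Here $\omega_{\lambda_0}(\zeta)\to0$ for each $\zeta$ as $\lambda_0\to\infty$.
\end{lem}

\begin{proof}
\emph{Step 1: rough bounds.} There is $M_1\ge1$ such that, for $0<h\le1$,
\begin{equation}\label{chain}
\K(J,\xi)\le C(H/h)^{M_1},\qquad H=\max_{J'\subset J,\ |J'|\le h}\K(J',\xi).
\end{equation}
To see this, cut $J$ at the points $z\pm h/2$, $z\in Z'(\xi)$. There are boundedly many pieces. Each either has length at most $h$, or lies at distance at least $h/2$ from $Z'(\xi)$, where \eqref{star} applies. Taking $h=1/\lara\xi$ we obtain
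\begin{equation}\label{poly}
\K([0,T],\xi)\le C\lara\xi^{M_1}.
\end{equation}
Now $\|A(t,\eta)-A(t,\xi)\|\le C|\eta-\xi|$. Duhamel's formula and Gronwall's lemma show that $\K(J',\eta)\le C\K(J,\xi)$ if $J'\subset J$ and $|J'|\le(\K(J,\xi)\lara{\eta-\xi})^{-1}$. Applying \eqref{chain} at $\eta$ gives
\begin{equation}\label{temper}
\K(J,\eta)\le C\big(\K(J,\xi)\lara{\eta-\xi}\big)^{2M_1}.
\end{equation}

\smallskip
\emph{Step 2: interpolation from a lattice.} Put $M_2=16M_1$, fix an integer $n_0\ge2M_1(M_2+2)$, and for $\lambda\ge1$ let
\[
\mathcal N_\lambda(\xi)=\{\eta\in\lambda\Z^n:\ |\eta-\xi|_\infty\le n_0\lambda\}.
\]
We claim that if $|J|\le\lambda^{-2}$ and $\K(J,\xi)\le\lambda^{M_2}$, then
\begin{equation}\label{interp}
\K(J,\xi)\le C\max_{\eta\in\mathcal N_\lambda(\xi)}\K(J,\eta).
\end{equation}
For $s\le t$ in $J$, the function $F(\zeta)=E(t,s,\xi+\lambda^2\zeta)$ is entire, of exponential type bounded by a fixed constant. By \eqref{temper}, $\|F(\zeta)\|\le C\lambda^{n_0}\lara\zeta^{2M_1}$ on $\R^n$. Its Fourier transform is thus supported in a fixed ball, so $F=F*\chi$ with a fixed Schwartz function $\chi$. Hence the derivatives of $F$ satisfy bounds of the same form. It follows that the derivatives of order $n_0$ of
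\[
\zeta\mapsto E(t,s,\xi+\lambda\zeta)=F(\zeta/\lambda)
\]
are $O(1)$ on the cube $[-n_0,n_0]^n$. On this cube the function therefore differs by $O(1)$ from a polynomial of degree less than $n_0$. By Lagrange interpolation, the value of this polynomial at $0$ is at most a constant times its maximum over the points of $\Z^n-\xi/\lambda$ in the cube. Since $\K\ge1$, this proves \eqref{interp}.

\smallskip
\emph{Step 3: arbitrary intervals.} We claim that, for some $M_3$, if $\lambda^{M_2/2}\le\K(J,\xi)\le\lambda^{M_2}$, then
\begin{equation}\label{level}
\K(J,\xi)\le C\delta^{-1}(1+|J|/\delta)^{M_3},\qquad
\delta=\lambda^{-M_2}+\min_{\eta\in\mathcal N_\lambda(\xi)}\dist(J,Z'(\eta)).
\end{equation}
This is clear if $\delta\le2\lambda^{-M_2}$. Otherwise all the distances are at least $\delta/2$. Then \eqref{interp} and \eqref{star} give $\K(J',\xi)\le C\delta^{-1}(1+|J|/\delta)^M$ for $J'\subset J$ with $|J'|\le\lambda^{-2}$. This settles the case $|J|\le\lambda^{-2}$. If $|J|>\lambda^{-2}$, then $\delta^{-1}\le\lambda^2|J|/\delta$, and \eqref{chain} gives
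\[
\K(J,\xi)\le C\lambda^{4M_1}(1+|J|/\delta)^{(M+1)M_1}.
\]
As $\lambda^{4M_1}\le\K(J,\xi)^{1/2}$ and $\delta\le T+1$, the claim follows.

\smallskip
\emph{Step 4: the weight.} Let $\lambda_k=\lambda_0^{2^k}$. Take $\theta\in C_c^\infty(\R^n)$ with $\theta\ge0$ and $\theta=1$ on $[-n_0,n_0]^n$. Put $d_{k,\eta}(t)=\lambda_k^{-M_2}+\dist(t,Z'(\eta))$ and
\[
g(t,\xi)=\lambda_0^{M_2}+\sum_{k\ge1}\ \sum_{\eta\in\lambda_k\Z^n,\ |\eta|\ge\lambda_k^2}\frac{\theta((\xi-\eta)/\lambda_k)}{d_{k,\eta}(t)}.
\]
For each $\xi$ and $k$, boundedly many $\eta$ contribute. If $\lambda_0$ is large, none contributes unless $\lambda_k\le|\xi|$. So $g$ is continuous and of polynomial growth. Since $\int_0^Td_{k,\eta}^{-1}\,dt\le C\log\lambda_k$, the first inequality in \eqref{Phi} holds with
\[
\omega_{\lambda_0}(\zeta)=C\sum_{k\ge1}\min(1,|\zeta|/\lambda_k)\log\lambda_k.
\]
The numbers $\log\lambda_k$ increase geometrically, and the numbers $\lambda_k^{-1}\log\lambda_k$ decrease at least geometrically. Splitting the sum at $\lambda_k=|\zeta|$ gives the stated properties of $\omega_{\lambda_0}$.

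To prove \eqref{Eg}, let $J=[s,t]$. We may assume $\K(J,\xi)>\lambda_0^{M_2}$. Then $\lambda_k^{M_2/2}\le\K(J,\xi)\le\lambda_k^{M_2}$ for some $k\ge1$. By \eqref{poly}, $\lambda_k^8\le C\lara\xi$, so all $\eta\in\mathcal N_{\lambda_k}(\xi)$ satisfy $|\eta|\ge\lambda_k^2$. Choose the $\eta$ which realises the minimum in \eqref{level}. Then $g(\cdot,\xi)\ge1/d_{k,\eta}$, where $d_{k,\eta}$ is $1$-Lipschitz with minimum $\delta$ on $J$. Consequently
\[
\log(1+|J|/\delta)\le\int_Jg\,dt,\qquad\delta^{-1}\le(1+|J|/\delta)\min_Jg.
\]
Inserting these in \eqref{level} proves \eqref{Eg}, with $C_1$ independent of $\lambda_0$.
\end{proof}

For a constant matrix $B$ we write $E_B$ for the fundamental matrix of $A+B$.

\begin{proposition}\label{prop:suf}
Condition \eqref{condC} implies statement {\rm(ii)} of Theorem \ref{thm:C}. It also implies that $E_B(t,s,\xi)$, $s\le t$, is polynomially bounded in $\xi$, uniformly for $B$ in bounded sets.
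\end{proposition}

\begin{proof}
Duhamel's formula, \eqref{Eg} and Gronwall's lemma give
\[
\|E_B(t,s,\xi)\|\le C_1g(s,\xi)\,e^{C_1(1+\|B\|)\Phi(T,\xi)}.
\]
With $\lambda_0$ fixed, the second assertion now follows from \eqref{Phi}.

Let $\mathcal Gf(t)=\int_{t_0}^tE(t,s,D_x)f(s)\,ds$. The problem in (ii) is equivalent to
\begin{equation}\label{inteq}
u=v+\mathcal GBu,\qquad v=E(t,t_0,D_x)u_0+\mathcal Gf.
\end{equation}
Suppose first that $B$, $f$ and $u_0$ have compact support in $x$. For $K>C_1$ and $l\ge0$ use the norm
\[
\big\|e^{-K\Phi(t,\xi)}(\lambda_0+|\xi|)^l\,\widehat u(t,\xi)\big\|_{L^2([t_0,T]\times\R^n)}.
\]
By \eqref{Eg} and Schur's test in the time variable, $\mathcal G$ has norm at most $C_1/(K-C_1)$. Let $\beta(\zeta)$ be a rapidly decreasing majorant of $(2\pi)^{-n}\|\widehat B(t,\zeta)\|$. By \eqref{Phi} and Young's inequality, multiplication by $B$ has norm at most
\[
\int\beta(\zeta)\,e^{K\omega_{\lambda_0}(\zeta)}(1+|\zeta|/\lambda_0)^l\,d\zeta.
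\]
By dominated convergence this tends to $\|\beta\|_{L^1}$ as $\lambda_0\to\infty$. Fix $K$ with $C_1(\|\beta\|_{L^1}+1)\le(K-C_1)/2$. For each $l$ we can then choose $\lambda_0$ so that $\mathcal GB$ has norm at most $1/2$.

Our norm is dominated by that of $L^2([t_0,T];H^l)$ and dominates that of $L^2([t_0,T];H^{l-C_1K})$, and $K$ does not depend on $l$. Therefore $\sum_k(\mathcal GB)^kv$ converges in $L^2([t_0,T];H^\infty)$ for every $v$ in this space. The sum solves \eqref{inteq}. It is continuous in $t$ by \eqref{inteq}, and then Lipschitz in $t$ by the differential equation.

In the general case we use the finite speed of propagation from Remark \ref{rem:first}. In a backward cone of sufficiently large aperture, $(\mathcal GB)^kv$ depends only on the values of $B$ and $v$ in that cone. Cutting off outside the cone shows that the series converges locally, with all $x$-derivatives, to a solution. If $u=\mathcal GBu$, the same argument gives $u=(\mathcal GB)^ku\to0$ in every cone, which proves uniqueness.
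\end{proof}

\subsection{Strong hyperbolicity: necessity}\label{ss:nec}

\begin{proposition}\label{prop:nec}
Let $m=1$. Suppose that $E_B(t,s,\xi)$, $s\le t$, is polynomially bounded in $\xi$, uniformly for $\|B\|\le z_0$, where $z_0>0$. Then \eqref{condC} holds.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:A}, $\rho\le C/d$. In view of \eqref{weak}, suppose for a contradiction that $\sigma d$ is unbounded. Choose a definable curve $(t(R),\xi(R))$ on which $\sigma d\ge R$. Put $h=d(t(R),\xi(R))/2$ and introduce the time variable $y$ by $t=t(R)+hy$, $0\le y\le1$. On this interval $d\asymp h$ and $\sigma\ge cR/h$. We write $E(y,y')$ for the fundamental matrix in the new variable, at the frequency $\xi(R)$.

\smallskip
\emph{Step 1: the form of $E$.} By Theorem \ref{thm:omin}(iii), the matrix $hA(t(R)+hy,\xi(R))$ satisfies the hypothesis of Theorem \ref{thm:Tur} at $y_0=1/2$, with $\eps=R^{-1/l}$ for a suitable $l$. We obtain $\widehat Ye^\Psi$ on a compact interval $J_0\subset(0,1)$, which we shrink so that the leading coefficient of $\det\widehat Y$ has no zero on it. Let $Y$ be the truncation of $\widehat Y$ at a large order $k_0$. In the unknown $Y^{-1}V$ the system has matrix $\partial_y\Psi+O(\eps^{k_0-M})$. By Remark \ref{rem:first}, its fundamental matrix $\widetilde E(y,y')$ is $O(\eps^{-M})$ for all $y,y'\in J_0$. Here $M$ does not depend on $k_0$. Duhamel's formula gives
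\[
\max_{J_0\times J_0}\|\widetilde E-e^{\Psi(y)-\Psi(y')}\|\le C\eps^{k_0-2M}\max_{J_0\times J_0}\|e^{\Psi(y)-\Psi(y')}\|.
\]
For $k_0>2M$ the last maximum is therefore $O(\eps^{-M})$, which forces $\Re\partial_y\Psi=0$ for $\eps>0$. Taking $k_0$ larger and grouping equal entries of $\partial_y\Psi$, we obtain
\begin{equation}\label{WKB}
E(y,y')=\sum_je^{i(\psi_j(y)-\psi_j(y'))}\,\Pi_j(y,y',\eps)+O(1).
\end{equation}
The $\psi_j$ are real polynomials in $1/\eps$ without constant term, with distinct $y$-derivatives. The matrices $\Pi_j$ are meromorphic in $\eps$, with coefficients analytic on $J_0\times J_0$. Let $k$ be the highest order of their poles. Since $\sum_j\Pi_j(y,y,\eps)=I$, we have $k\ge0$, and $E=O(\eps^{-k})$.

\smallskip
\emph{Step 2: the amplitude is large.} Let $[s,s']$ be the $t$-interval corresponding to $J_0$. The constant $\gamma=\sigma(s)\ge cR/h$ is admissible on it for large $R$. For $\varphi=\pm e^{-\gamma(t-s)}$ we have $W(t)\asymp W(s)e^{-\gamma(t-s)}$. By \eqref{sigma} and \eqref{ell},
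\[
\|S(s)\|=\|P(s,\gamma)\|\ge c\gamma W(s).
\]
Choose a solution with $|V(s)|=1$ and $|\lara{SV,V}(s)|=\|S(s)\|$, and integrate $\partial_t\lara{SV,V}=-w|V|^2$ over $[s,s']$. By \eqref{Sw},
\[
c\gamma\le C\eps^{-2k}\big(\gamma^{-1}+\lara\xi^re^{-cR}\big).
\]
Both $\gamma$ and $|\xi|$ are definable in $R$, hence polynomially bounded. So $\eps^{-k}\ge c\gamma$, and
\begin{equation}\label{big}
h\eps^{-k}\ge cR.
\end{equation}
In particular $k>0$.

\smallskip
\emph{Step 3: rank one perturbations.} After relabelling, some entry $(\Pi_1)_{\alpha\beta}$ equals $\eps^{-k}(\pi(y,y')+O(\eps))$ with $\pi\not\equiv0$. Let $B_z$ have the entry $z$ in position $(\beta,\alpha)$ and zeros elsewhere. Let $\mathcal V_z$ be the Volterra operator on $L^2(J_0)$ with kernel $(E_{B_z})_{\alpha\beta}(y,y')$, $y'\le y$. Duhamel's formula reads $\mathcal V_z=\mathcal V_0+zh\mathcal V_0\mathcal V_z$, so
\[
\mathcal V_z=\sum_{j\ge0}(zh)^j\mathcal V_0^{\,j+1},\qquad z\in\C.
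\]
By hypothesis $\|\mathcal V_z\|\le R^{M'}$ for $|z|\le z_0$ and some $M'$. Cauchy's inequalities give
\begin{equation}\label{Cauchy}
(z_0h)^j\|\mathcal V_0^{\,j+1}\|\le R^{M'}\qquad\text{for all }j.
\end{equation}

On the other hand, let $\mathcal T$ be the Volterra operator with kernel $\pi$. For $j\ne1$ the functions $e^{i(\psi_1-\psi_j)}$ tend weakly to zero as $\eps\to0$. This follows by integrating by parts away from the finitely many zeros of the leading coefficient of $\partial_y(\psi_1-\psi_j)$. Volterra operators with bounded kernels are compact. Hence, by \eqref{WKB}, the uniformly bounded operators $\eps^ke^{-i\psi_1}\mathcal V_0e^{i\psi_1}$ converge strongly to $\mathcal T$, and their powers converge strongly to the powers of $\mathcal T$.

No power of $\mathcal T$ vanishes. Indeed, by analyticity $\pi=b(y)(y-y')^{l_0-1}/(l_0-1)!+O(|y-y'|^{l_0})$ with $l_0\ge1$ and $b\not\equiv0$. The kernel of $\mathcal T^j$ then has the leading term $b(y)^j(y-y')^{jl_0-1}/(jl_0-1)!$. Consequently $\|\mathcal V_0^{\,j+1}\|\ge c_j\eps^{-k(j+1)}$ for each fixed $j$ and large $R$, with $c_j>0$. Now \eqref{big} and \eqref{Cauchy} give $R^j\le C_jR^{M'}$, which is false for $j>M'$.
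\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Proposition \ref{prop:suf} shows that (iii) implies (ii), and (ii) clearly implies (i). Assume (i). By Remark \ref{rem:first}, the closed sets
\[
\{B:\ \|E_B(t,s,\xi)\|\le j\lara\xi^j\ \text{ for all }s\le t\text{ and }\xi\},\qquad j=1,2,\dots,
\]
cover $\C^{N\times N}$. By Baire's theorem one of them contains a ball, with centre $B_0$ say. By Proposition \ref{prop:nec}, $A+B_0$ satisfies \eqref{condC}. Proposition \ref{prop:suf}, applied to $A+B_0$, shows that $E_B$ is polynomially bounded uniformly for $\|B\|\le1$. Proposition \ref{prop:nec}, applied now to $A$, gives (iii).
\end{proof}

\section{Examples and remarks on the conditions \eqref{condA} and \eqref{condC}}\label{S:ex}

The first three examples show how known criteria arise from ours. In the second and third we enlarge $Z$ so that \eqref{tame} holds for the coefficients involved.

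\begin{example}
Let $A$ and the $a_k$ be independent of $t$. Let $\lambda_j(\xi)$ be the eigenvalues of $A$, and put $\alpha=\max(0,\Re\lambda_1,\dots,\Re\lambda_N)$. The roots of $q$ are among the numbers $\lambda_j+\overline{\lambda_k}$. They include every $2\Re\lambda_j$, as one sees by taking for $V(0)$ an eigenvector. Hence $2\alpha\le\rho\le2\sqrt2\,\alpha$, and \eqref{condA} is the Petrowsky--G\aa rding condition. For $\gamma>2\alpha$, \eqref{Lyap} gives
\[
\frac{P(\xi,\gamma)}{q(\xi,\gamma)}=\int_0^\infty e^{-\gamma t}e^{tA(\xi)^*}e^{tA(\xi)}\,dt.
\]
If $A$ is homogeneous of degree one, \eqref{condC} says that $\alpha=0$ and that this integral, for fixed $\gamma>0$, is bounded in $\xi$. This is a form of the uniform symmetrisability condition of \cite{KY}.
\end{example}

\begin{example}\label{ex:2}
Consider $y''+\omega(t,\xi)y=0$ with $\omega$ real, $\omega\not\equiv\pm1$, and $V=(y,y')$. Put $f=|V|^2$ and $Y=(|y|^2)'$. Then $f'=(1-\omega)Y$ and $2f-Y'=2(1+\omega)|y|^2$. So $r=3$, and $Lf=0$ is the equation
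\[
Y''-\frac{\omega'}{1+\omega}Y'+4\omega Y+\frac{2\omega'}{1+\omega}f=0,\qquad Y=\frac{f'}{1-\omega}.
\]
Thus
\[
q/a_3=\tau^3+O(d^{-1})\tau^2+\big(4\omega+O(d^{-2})\big)\tau+O\big((1+|\omega|)d^{-1}\big).
\]
When $|\omega|d^2$ is large, two roots are asymptotic to $\pm2\sqrt{-\omega}$ and the third is $O(1/d)$. Otherwise all three are $O(1/d)$. Hence $\rho+1/d\asymp\sqrt{\omega_-}+1/d$, where $\omega_-=\max(-\omega,0)$.

For $\omega=t^{2k}\xi^2+t^l\xi$ with $l<2k$, scaling shows that $\|\sqrt{\omega_-}\|_{1,\infty}$ is of order $|\xi|^{(k-l-1)/(2k-l)}$ as $\xi\to-\infty$. So the problem is $C^\infty$ well-posed exactly when $l\ge k-1$. Otherwise its Gevrey threshold is $(2k-l)/(k-l-1)$, in agreement with Ivrii \cite{Iv}.
\end{example}

\begin{example}
Let $A=i\xi\left(\begin{smallmatrix}0&1\\a(t)&0\end{smallmatrix}\right)$ with $0\le a\le1/2$. The same elimination gives the monic relation
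\[
q=\tau^3+O(1)\tau^2+\big(4a\xi^2+O(1)\big)\tau+O(\xi^2|a'|).
\]
Hence $\rho\le C/d$. When $\gamma d$ is large, one finds $q(\gamma)\asymp\gamma(\gamma^2+a\xi^2)$ and, from \eqref{P}, $\|P(\gamma)\|\asymp\gamma^2+\xi^2$. Therefore
\[
\sigma+1/d\asymp\min(|\xi|^{1/2},a^{-1/2})+1/d.
\]
The system is always well-posed. It is strongly hyperbolic exactly when $a^{-1/2}$ belongs to weak $L^1$, that is, when all zeros of $a$ have order at most two. At interior zeros this is effective hyperbolicity. The case of a double zero shows that weak $L^1$ cannot be replaced by $L^1$ in \eqref{condC}.
\end{example}

\begin{example}\label{ex:log}
For constant coefficients $\mathcal I(R)\le\Lambda(R)$, so $\nu=0$. In contrast, the weakly hyperbolic equation
\[
\partial_t^4u+(t\partial_t)^2D_x^2u-D_x^3u=0,\qquad 0\le t\le1,
\]
has $\kappa=1/2$ and $\nu=1$. Its Fourier transform is $y''''+\xi^2(t^2y''+ty')=\xi^3y$.

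For the lower bound take $\xi=k^2$, with $k$ a multiple of $4$. There is a polynomial solution $y=\sum_{j\le k/4}c_jt^{4j}$, where $c_0=1$ and
\[
(4j+1)(4j+2)(4j+3)(4j+4)\,c_{j+1}=k^4(k^2-16j^2)\,c_j.
\]
All the $c_j$ are positive, so
\[
G(k^2)\ge y(1)\ge c_{k/4}=\frac{k^k}{k!}\prod_{j<k/4}(k^2-16j^2)\ge k^{k/4}.
\]

For the upper bound let $|\xi|\ge1$. On $0\le t\le|\xi|^{-1/4}$, the energy $\sum_{j\le3}|\xi|^{-3j/2}|y^{(j)}|^2$ grows at rate $O(|\xi|^{3/4})$. For larger $t$ put $\gamma=|\xi|^{1/2}/t$ and $z=y''-\xi t^{-2}y$. Then $y''''=-t^2\xi^2z-t\xi^2y'$, and the energy
\[
\mathcal E=|y'''|^2+t^2\xi^2\big(|z|^2+\gamma^2|y'|^2+\gamma^4|y|^2\big)
\]
satisfies $\mathcal E'\le C\gamma\mathcal E$. Hence $\log G(R)\le CR^{1/2}\log R$. The equation is well-posed in the Gevrey classes of order $p<2$, but not even in the Beurling class of order $2$.
\end{example}

\begin{remark}
Suppose that the entries of $A$ are polynomials in $(t,\xi)$ with algebraic coefficients, and that $T$ is algebraic. Then $\rho$, $\sigma$ and $\Lambda$ are semialgebraic. By the Tarski--Seidenberg theorem, a finite algorithm decides \eqref{condA} and \eqref{condC} and computes the Gevrey threshold $1/\kappa$.
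\end{remark}

\begin{remark}
For scalar equations with analytic coefficients, Theorem \ref{thm:A} replaces the sufficient conditions of \cite{JT,GR13} by a necessary and sufficient one, which is again expressed through the coefficients. The theorem of \cite{GR13} also allows lower order terms which are only continuous or bounded in $t$. Such terms are covered here only in the strongly hyperbolic case of Theorem \ref{thm:C}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CGOT} F. Colombini, T. Gramchev, N. Orr\`u and G. Taglialatela. On some hyperbolic equations of third order. \emph{Ann. Mat. Pura Appl.} (2022), doi:10.1007/s10231-022-01236-4.

\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo. Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time. \emph{Ann. Scuola Norm. Sup. Pisa} 10 (1983), 291--312.

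\bibitem{CNR} F. Colombini, T. Nishitani and J. Rauch. Weakly hyperbolic systems by symmetrization. arXiv:1508.03945.

\bibitem{CO} F. Colombini and N. Orr\`u. Well-posedness in $C^\infty$ for some weakly hyperbolic equations. \emph{J. Math. Kyoto Univ.} 39 (1999), 399--420.

\bibitem{CS} F. Colombini and S. Spagnolo. An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$. \emph{Acta Math.} 148 (1982), 243--253.

\bibitem{DA} M. D'Abbicco. A sufficient condition for well-posedness for systems with time-dependent coefficients. \emph{Kyoto J. Math.} 50 (2010), no.~2.

\bibitem{DS} P. D'Ancona and S. Spagnolo. A remark on uniformly symmetrizable systems. \emph{Adv. Math.} 158 (2001), 18--25.

\bibitem{vdD} L. van den Dries. A generalization of the Tarski--Seidenberg theorem, and some nondefinability results. \emph{Bull. Amer. Math. Soc.} 15 (1986), 189--193.

\bibitem{DM} L. van den Dries and C. Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84 (1996), 497--540.

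\bibitem{DSp} L. van den Dries and P. Speissegger. O-minimal preparation theorems. In \emph{Model theory and applications}, Quad. Mat. 11 (2002), 87--116.

\bibitem{Ga} L. G\aa rding. Linear hyperbolic partial differential equations with constant coefficients. \emph{Acta Math.} 85 (1951), 1--62.

\bibitem{GJ} C. Garetto and C. J\"ah. Well-posedness of hyperbolic systems with multiplicities and smooth coefficients. arXiv:1603.03602.

\bibitem{GR13} C. Garetto and M. Ruzhansky. On weakly hyperbolic equations with analytic principal part. arXiv:1301.3346.

\bibitem{GR15} C. Garetto and M. Ruzhansky. On $C^\infty$ well-posedness of hyperbolic systems with multiplicities. arXiv:1512.06243.

\bibitem{Iv} V. Ya. Ivrii. Well-posedness conditions in Gevrey classes for the Cauchy problem for hyperbolic operators with characteristics of variable multiplicity. \emph{Siberian Math. J.} 17 (1976), 921--931.

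\bibitem{JT} E. Jannelli and G. Taglialatela. Homogeneous weakly hyperbolic equations with time dependent analytic coefficients. \emph{J. Differential Equations} 251 (2011), 995--1029.

\bibitem{Ka} K. Kajitani. Strongly hyperbolic systems with variable coefficients. \emph{Publ. Res. Inst. Math. Sci.} 9 (1974), 597--612.

\bibitem{KY} K. Kasahara and M. Yamaguti. Strongly hyperbolic systems of linear partial differential equations with constant coefficients. \emph{Mem. Coll. Sci. Univ. Kyoto Ser. A} 33 (1960), 1--23.

\bibitem{LR} J.-M. Lion and J.-P. Rolin. Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles. \emph{Ann. Inst. Fourier} 47 (1997), 859--884.

\bibitem{N84} T. Nishitani. A necessary and sufficient condition for the hyperbolicity of second order equations in two independent variables. \emph{J. Math. Kyoto Univ.} 24 (1984), 91--104.

\bibitem{N98} T. Nishitani. Hyperbolicity of two by two systems with two independent variables. \emph{Comm. Partial Differential Equations} 23 (1998), 1061--1110.

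\bibitem{N14} T. Nishitani. \emph{Hyperbolic systems with analytic coefficients}. Lecture Notes in Math. 2097, Springer, 2014.

\bibitem{Pe} I. G. Petrowsky. \"Uber das Cauchysche Problem f\"ur ein System linearer partieller Differentialgleichungen im Gebiete der nichtanalytischen Funktionen. \emph{Bull. Univ. \'Etat Moscou, Sect. A} 1 (1938), no.~7, 1--74.

\bibitem{TV} G. Taglialatela and J. Vaillant. Necessary and sufficient conditions for hyperbolicity and weak hyperbolicity of systems with constant multiplicity, part I. \emph{Electron. J. Differential Equations} 2019, no.~130, 1--54.

\bibitem{Tu} H. L. Turrittin. Asymptotic expansions of solutions of systems of ordinary linear differential equations containing a parameter. In \emph{Contributions to the theory of nonlinear oscillations II}, Princeton Univ. Press, 1952, 81--116.

\bibitem{W10} S. Wakabayashi. On the Cauchy problem for hyperbolic operators of second order whose coefficients depend only on the time variable. \emph{J. Math. Soc. Japan} 62 (2010), 95--133.

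\bibitem{W15} S. Wakabayashi. On the Cauchy problem for a class of hyperbolic operators whose coefficients depend only on the time variable. \emph{Tsukuba J. Math.} 39 (2015), 121--163.

\bibitem{Wa} W. Wasow. \emph{Linear turning point theory}. Springer, 1985.

\end{thebibliography}

\end{document}
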